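# First eigenfunctions of the $p$-Laplacian need not converge as $p\to\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth star-shaped domains on which the normalized first eigenfunction of the $p$-Laplacian has no limit as $p\to\infty$. Thus variational $\infty$-ground states are not unique, which settles an open problem. We also find the size of the oscillation. If a domain of inradius $1$ is star-shaped with respect to a ball of radius $1-\varepsilon$, any two cluster points differ by $O(\sqrt\varepsilon)$, and this order is attained.

## 1. Introduction

Juutinen, Lindqvist and Manfredi [JLM] identified the limit of the eigenvalue problem for the $p$-Laplacian. Let $\Omega\subset\mathbb R^n$ be a bounded domain, scaled to have inradius $1$, and let $u_p$ be its first Dirichlet $p$-eigenfunction, with $\max u_p=1$. Along subsequences $p\to\infty$, the functions $u_p$ converge uniformly to positive viscosity solutions of
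$$\min\{|\nabla u|-u,\,-\Delta_\infty u\}=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \max u=1. \tag{1.1}$$
Positive solutions of (1.1) are called *ground states*, and those obtained as such limits are called *variational*. Whether the variational ground state is unique, that is, whether the whole family $u_p$ converges, has remained open; see [BBT, Remark 2.6]. Yu [Y] proved uniqueness in stadium-like domains, where the distance function solves (1.1). The structure of variational ground states in convex domains is studied in [CF, LL]. Hynd, Smart and Yu [HSY] found a dumbbell with several ground states. Their additional solutions are not variational, so that example leaves the question undecided.

We give a negative answer in every dimension $n\ge2$, with domains that are smooth and as close to convex as we wish. Suppose that $\Omega$ is star-shaped with respect to a ball of radius $1-\varepsilon$. We prove, with an absolute constant $C$, that
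$$\limsup_{p,q\to\infty}\|u_p-u_q\|_\infty\le C\operatorname{diam}(\Omega)\sqrt\varepsilon .$$
For every small $\varepsilon>0$ we then construct such a domain, of class $C^\infty$ and diameter at most $9$, for which
$$\limsup_{p,q\to\infty}\|u_p-u_q\|_\infty\ge\sqrt\varepsilon/30 .$$

The method is in the spirit of the slope estimate of Daniilidis and Drusvyatskiy [DD]. They compare two convex functions along a steepest descent curve of one of them, control the other through its slope, and treat slopes below a threshold separately. Balancing the errors yields a square root. Here a threshold is built into (1.1), and we use the concavity of minima over balls. We handle these minima as in [CEG, AS]. The resulting stability estimate gives the upper bound, and it also supplies the barrier needed in the counterexample. The rest of the construction is inspired by the sensitivity of double wells to tiny perturbations [S] and by the non-convergence of Gibbs measures at zero temperature [CH, CR].

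## 2. Notation and preliminaries

We write $B(x,r)$ for the open ball and $d_\Omega=\operatorname{dist}(\cdot,\mathbb R^n\setminus\Omega)$. A domain is *star-shaped with respect to a ball* if it contains every segment joining one of its points to a point of the ball. Recall that $\Delta_\infty\varphi=\langle D^2\varphi\,\nabla\varphi,\nabla\varphi\rangle$.

A *$\Lambda$-subsolution* is a continuous function $u\ge0$, $u\not\equiv0$, which vanishes outside $\Omega$ and has the following property: if a $C^2$ function $\varphi$ touches $u$ from above at a point of $\Omega$, then $|\nabla\varphi|\le\Lambda u$ or $\Delta_\infty\varphi\ge0$ there. A *supersolution* is a continuous function $v>0$ on $\Omega$ such that $|\nabla\varphi|\ge v$ and $\Delta_\infty\varphi\le0$ wherever $\varphi$ touches $v$ from below. A ground state is both a $1$-subsolution and a supersolution. Put
$$\overline u_z(\rho)=\max_{\bar B(z,\rho)}u,\qquad \underline v_z(\rho)=\min_{\bar B(z,\rho)}v .$$
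For such $u$ and $v$ we use four properties.

**(P1)** If $\bar B(z,r)\subset\Omega$, then $\underline v_z$ is concave on $[0,r]$. Consequently $v(y)\ge v(z)(1-|y-z|/r)$ for $y\in B(z,r)$ whenever $B(z,r)\subset\Omega$.

**(P2)** If $\bar B(x,2r)\subset\Omega$, there are points $w\in\bar B(x,r)$ and $y\in\bar B(w,r)$ with $v(w)\le(1-r)v(x)$ and $v(y)\le(1-2r)v(x)$.

**(P3)** Let $0<a<a'$ and $L\ge\Lambda\overline u_z(a)$. If $\overline u_z(\rho)\le\overline u_z(a)+L(\rho-a)$ on $[a,a']$, then $u(z)\ge\overline u_z(a)-La$.

**(P4)** The function $u$ is Lipschitz with constant $\Lambda\max u$. In particular, ground states are $1$-Lipschitz and bounded by $d_\Omega$.

These are variants of comparison with cones [CEG]. We include the proofs.

For (P1), suppose that the nonincreasing function $\underline v_z$ falls below a chord over $[\rho_1,\rho_2]$. Then it also falls below a smooth function $\psi$ with the same endpoint values and $\psi'<0<\psi''$. So $v-\psi(|\cdot-z|)$ has a negative minimum in the open annulus. This is impossible, because $\Delta_\infty\psi(|\cdot-z|)=(\psi')^2\psi''>0$.

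For (P2), let $w$ minimize $v$ on $\bar B(x,r)$ and put $S=(v(x)-v(w))/r$. By (P1), $v\ge v(x)-S|\cdot-x|$ on this ball. If $S<S'<v(x)$, the minimizers of $v+S'(|\cdot-x|^2+\tau^2)^{1/2}$ on the ball tend to $x$ as $\tau\downarrow0$, and they violate the condition $|\nabla\varphi|\ge v$. Hence $S\ge v(x)$, and $|w-x|=r$. For $z$ in the open segment $(x,w)$ we have $v(z)\ge v(w)+S|z-w|$. Concavity of $\underline v_z$ therefore gives $\underline v_z(r)\le v(z)-Sr$. Letting $z\to w$ yields $\underline v_w(r)\le v(x)-2Sr$.

For (P3), suppose that the conclusion fails. Choose a smooth $\psi$ on $[0,a']$ with $\psi(0)=0$, $\psi'>L$, $\psi''<0$ and $u(z)<\overline u_z(a)-\psi(a)$. The maximum of $u-\psi(|\cdot-z|)$ over $\bar B(z,a')$ is attained at a point $x$ with $0<|x-z|\le a$ and $u(x)>0$. There $\psi'>\Lambda u(x)$ and $(\psi')^2\psi''<0$, a contradiction.

For (P4), take $L=\Lambda\max u$. By (P3), the maximum of $\overline u_z(\rho)-L\rho$ over $\rho\ge0$ is attained at $\rho=0$.

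We come to the two descent estimates. The first turns a pointwise comparison of $u(\cdot/\lambda)$ with $v$ into a comparison with cones.

**Lemma 2.1 (Descent estimation I).** *Let $\Omega$ be bounded and star-shaped with respect to $B(0,1-\varepsilon)$. Let $u$ be a $1$-subsolution and $v$ a supersolution. For $\lambda\in(0,1)$ set*
$$\theta(\lambda)=\max_{\xi\in\overline\Omega}\frac{u(\xi)}{v(\lambda\xi)},\qquad t=(1-\varepsilon)(1-\lambda),\qquad R=\lambda+t .$$
*Then*
$$u(\xi)\Big(1-\frac{|y-\lambda\xi|}{R}\Big)\le\theta(\lambda)\,v(y)\qquad\text{for }\xi\in\Omega,\ |y-\lambda\xi|\le t .$$

**Proof.** Since $\Omega$ is open and star-shaped, it contains both $\lambda\Omega+\bar B(0,t)$ and $\lambda\overline\Omega+B(0,t)$. The function $U=u(\cdot/\lambda)$ is a $(1/\lambda)$-subsolution on $\lambda\Omega$. Fix $\delta>0$ and put
$$m=\sup\Big\{\frac{U(x)(R-|x-y|)}{v(y)+\delta}:\ x\in\lambda\Omega,\ |x-y|\le t\Big\}.$$
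The quotient is at most $U(x)/\delta$, so the supremum is attained. The function $V=m(v+\delta)$ has concave radial minima, and
$$U(x)(R-|x-y|)\le V(y)\qquad(x\in\lambda\Omega,\ |x-y|\le t). \tag{2.1}$$
Call $(x,y)$ *tight* if $|x-y|\le t$ and $V(y)\le\lambda U(x)$. By (2.1), a tight pair satisfies $|x-y|=t$ and $V(y)=\lambda U(x)$. Tight pairs form a compact set, because $U(x)\ge m\delta/\lambda$ on them.

(i) *There is no tight pair.* Otherwise choose one with $V(y)$ minimal. We shall move it further downhill. Let $w$ be the midpoint of $x$ and $y$. Let $z\in[x,w]$ be at distance $a\in(0,t/2)$ from $x$, with $a$ so small that $z\in\lambda\Omega$. Then $\bar B(w,t/2+a)\subset\bar B(z,t)\subset\Omega$.

By (2.1) we have $\underline V_w(t/2)=V(y)$ and $\underline V_w(t/2-\sigma)\ge V(y)+\sigma U(x)$ for $0\le\sigma\le t/2$. By concavity there is a slope $L\ge U(x)$ such that
$$\underline V_w(t/2-\sigma)\le V(y)+L\sigma\qquad(-a\le\sigma\le t/2). \tag{2.2}$$
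For $0\le\sigma\le t/2$, points of $\bar B(z,a+\sigma)$ and $\bar B(w,t/2-\sigma)$ are at most $t$ apart. Hence (2.1) and (2.2) give
$$\lambda\overline U_z(a+\sigma)\le V(y)+L\sigma,$$
with equality at $\sigma=0$. Since $L\ge U(x)=\overline U_z(a)$, property (P3) applies to $\lambda U$ with $\Lambda=1/\lambda$. Together with (2.2), it yields
$$\lambda U(z)\ge V(y)-La\ge\underline V_w(t/2+a).$$
If $y'$ minimizes $V$ on $\bar B(w,t/2+a)$, then $(z,y')$ is tight and $V(y')<V(y)$. This is a contradiction.

(ii) Let $(x,y)$ realize $m$, and put $r=|x-y|$. By (i), $r<t$. The concave function $\underline V_x(\rho)-U(x)(R-\rho)$ is nonnegative on $[0,t]$ and vanishes at $r$. If $r>0$, it vanishes at $t$ as well, which produces a tight pair. So $x=y$ and $m\le R\,\theta(\lambda)$. Let $\delta\downarrow0$ in (2.1). $\square$

The second estimate shows that these cones prevent $\theta$ from growing.

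**Proposition 2.2 (Descent estimation II).** *Let $D\ge1$ and $0<D\sqrt\varepsilon\le1/400$. Let either $T_\lambda=1-\lambda$ for all $\lambda$, or $T_\lambda\equiv1$. Let $v$ be a supersolution in $\Omega$, and let $u\ge0$, $u\not\equiv0$, be continuous on a compact set $Q\subset\bar B(0,D)$. Assume that $\bar B(\lambda\xi,T_\lambda/2)\subset\Omega$ for $\xi\in Q$ and $\lambda\in[0,1)$, and put $\theta(\lambda)=\max_{\xi\in Q}u(\xi)/v(\lambda\xi)$. Suppose that*
$$u(\xi)\big(1-(1+2\varepsilon T_\lambda)|y-\lambda\xi|\big)\le\theta(\lambda)v(y) \tag{2.3}$$
*for $\lambda\in(0,1)$, $\xi\in Q$ and $|y-\lambda\xi|\le T_\lambda/2$. Then, with an absolute constant $C$,*
$$\theta(1-\sqrt\varepsilon)\le e^{CD\sqrt\varepsilon}\,\theta(0).$$

**Proof.** Put $K=400D\sqrt\varepsilon$ and $N=10^5\varepsilon$; both are at most $1$. Fix $\lambda_1\in(1-\sqrt\varepsilon,1)$ and consider the increasing function
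$$\psi(\lambda)=-K\sqrt{\lambda_1-\lambda}-N\log(\lambda_1-\lambda),\qquad 0\le\lambda<\lambda_1 .$$
Let $\lambda$ maximize $\theta e^{-\psi}$ on $[0,\lambda_1)$. We claim that $\lambda\le\sqrt\varepsilon/D$.

Suppose not. Write $T=T_\lambda$ and $s=\lambda_1-\lambda\le T$, and set
$$h=\min\Big\{\frac{\sqrt\varepsilon\,T^{3/2}}{D},\ \frac{sT}{300}\Big\},\qquad\Theta_\pm=\frac{\theta(\lambda\pm h)}{\theta(\lambda)} .$$
Then $0<\lambda-h<\lambda+h<\lambda_1$ and $hD\le T/8$. Let $\xi$ realize $\theta(\lambda)$, put $x=\lambda\xi$ and $r=T/8$, and take $w,y$ from (P2). With $q=\langle w-x,\xi\rangle/r$ we have
$$|w-(\lambda\pm h)\xi|\le r\mp hq+\frac{h^2D^2}{2r}\le r\mp hq+4\varepsilon T^2 .$$
Both $w$ and $y$ lie within $3T/8$ of $(\lambda\pm h)\xi$, and $7T/8\le T_{\lambda\pm h}\le9T/8$. We may therefore apply (2.3) to $y$ at $\lambda+h$ and to $w$ at $\lambda-h$. Dividing by $u(\xi)=\theta(\lambda)v(x)$, we get
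$$(1-2r)\Theta_+\ge1-2r+hq-5\varepsilon T^2,\qquad(1-r)\Theta_-\ge1-r-hq-5\varepsilon T^2 .$$
Adding these eliminates $q$:
$$(1-T/4)(\Theta_+-1)+(1-T/8)(\Theta_--1)\ge-10\varepsilon T^2. \tag{2.4}$$

Next put $\gamma=\psi'(\lambda)=K/(2\sqrt s)+N/s$. On $[\lambda-h,\lambda+h]$, the logarithmic derivative of $(e^\psi)'$ is $\psi''/\psi'+\psi'$, which lies in $[0,6/s]$. Since $6h/s\le T/50$, maximality of $\lambda$ gives
$$\Theta_+-1\le\gamma h(1+T/32),\qquad\Theta_--1\le-\gamma h(1-T/32).$$
So the left side of (2.4) is at most $-\gamma hT/16$, and hence $\gamma h\le160\,\varepsilon T$. But the two possible values of $h$ give $\gamma h\ge200\,\varepsilon T$ and $\gamma h\ge NT/300>300\,\varepsilon T$, respectively. This proves the claim.

By (P1) on $B(0,1/2)$, the claim implies $\theta(\lambda)\le\theta(0)/(1-2\sqrt\varepsilon)$. Therefore
$$\theta(1-\sqrt\varepsilon)\le\frac{\theta(0)}{1-2\sqrt\varepsilon}\,e^{\psi(1-\sqrt\varepsilon)-\psi(0)} .$$
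As $\lambda_1\uparrow1$, the exponent tends to a limit not exceeding $K+N\log(1/\sqrt\varepsilon)\le K+10^5\sqrt\varepsilon$. $\square$

We now turn to finite $p>n$. For a bounded domain $G$, let
$$\mu_p(G)=\min\Big\{\int|\nabla w|^p\Big/\int|w|^p:\ 0\ne w\in W_0^{1,p}(G)\Big\}.$$
The minimizer is unique up to a factor and can be taken positive [L]. We normalize its maximum to be $1$ and extend it by zero. If $G$ has inradius $1$, these functions are equicontinuous for large $p$, and each of their uniform cluster points as $p\to\infty$ is a ground state [JLM].

The next lemma distinguishes domains that have the same inradius.

**Lemma 2.3 (Eigenvalue estimation).** *Let $G\supset B(0,1)$ be a bounded domain of inradius $1$, with contact set $A=\mathbb S^{n-1}\setminus G$.*

*(i) If $A$ has zero surface measure, then $p^{-n}\mu_p(G)\to0$.*

*(ii) Suppose that $d_G<1$ away from $0$, and that $A$ is a neighborhood in $\mathbb S^{n-1}$ of a finite set $Z$ with $0\in\operatorname{int}\operatorname{conv}Z$. Then $\liminf_{p\to\infty}p^{-n}\mu_p(G)>0$.*

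**Proof.** (i) For $r>0$ put $h(\nu)=\kappa(\operatorname{dist}(\nu,A)-r)_+$ on $\mathbb S^{n-1}$, and let $\varrho=1+h^2$. Choose $\kappa\in(0,1/2]$ so small that $\{s\nu:0\le s<\varrho(\nu)\}\subset G$. On this set, the test function $w(s\nu)=(1-s/\varrho(\nu))_+$ satisfies
$$|\nabla w|^2\le(\varrho^2+h^2)/\varrho^4\le1\quad\text{a.e.},$$
and the last inequality is strict where $h>0$. Thus $\limsup_p\int|\nabla w|^p$ is at most the surface measure of $\{h=0\}$ divided by $n$. This bound tends to $0$ with $r$. On the other hand, $\int w^p\ge\int(1-|x|)_+^p\,dx\ge c_np^{-n}$.

(ii) Choose $c>0$ with $\max_{\zeta\in Z}\langle\zeta,x\rangle\ge2c|x|$ for all $x$. Choose $r\in(0,c]$ so small that every ray issued from $B(0,r)$, in a direction within $r$ of $Z$, meets the unit sphere in $A$.

Given $|x|<r$, pick $\zeta\in Z$ with $\langle\zeta,x\rangle\ge2c|x|$. If $|\nu-\zeta|\le r$, the ray $x+s\nu$ reaches $A$ at some $s\le1-c|x|$. Integrating along this ray and using Hölder's inequality, we obtain for $w\in C_c^\infty(G)$
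$$|w(x)|^p\le\Big(\frac{p-1}{p-n}\Big)^{p-1}(1-c|x|)^{p-n}\int_0^\infty|\nabla w(x+s\nu)|^ps^{n-1}\,ds .$$
The first factor is bounded for $p\ge2n$. Average over these directions $\nu$ and integrate in $x$. By density, the first eigenfunction $g_p$ satisfies
$$\int_{B(0,r)}g_p^p\le C_Gp^{-n}\int|\nabla g_p|^p=C_Gp^{-n}\mu_p(G)\int g_p^p .$$
All cluster points of $g_p$ are bounded by $d_G$. So there is $c_0>0$ such that $g_p\le1-c_0$ outside $B(0,r)$ for large $p$. By equicontinuity, $g_p\ge1-c_0/2$ on some ball of fixed radius. Hence $\int_{B(0,r)}g_p^p\big/\int g_p^p\to1$, and the assertion follows. $\square$

The last tool is a standard use of Picone's inequality [L, AH].

**Lemma 2.4 (Comparison).** *Let $u_p$ and $g_p$ be the first eigenfunctions of $\Omega$ and $G$, and assume that $\mu_p(\Omega)<\mu_p(G)$. Suppose that $G$ contains $\Omega_+=\Omega\cap\{x_1>0\}$ and the nonempty set $\Sigma=\overline\Omega\cap\{x_1=0\}$. Then $u_p\le Mg_p$ in $\Omega_+$, where $M=\max_\Sigma u_p/g_p$.*

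**Proof.** Write $u=u_p$, $g=Mg_p$ and $g_\delta=g+\delta$. The restriction $F_\delta$ of $(u^p-g_\delta^p)_+$ to $\Omega_+$ has compact support there. Test the equation for $u$ with $F_\delta/u^{p-1}$, test the equation for $g$ with $F_\delta/g_\delta^{p-1}$, and subtract. Picone's inequality
$$|\nabla a|^p\ge|\nabla b|^{p-2}\langle\nabla b,\nabla(a^p/b^{p-1})\rangle,$$
used for $(a,b)=(u,g_\delta)$ and $(g_\delta,u)$, gives
$$\int_{\Omega_+}\big(\mu_p(\Omega)-\mu_p(G)(g/g_\delta)^{p-1}\big)F_\delta\ge0 .$$
Letting $\delta\downarrow0$ shows that $(u^p-g^p)_+=0$ in $\Omega_+$. $\square$

## 3. Main results

We first prove the stability estimate, since the counterexample relies on it.

**Theorem 3.1 (Robust determination).** *There is an absolute constant $C$ with the following properties. Let $\Omega\subset\mathbb R^n$ be a bounded domain of inradius $1$, let $0<\varepsilon<1$, and let $u,v$ be ground states.*

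*(i) If $[y,z]+B(0,1-\varepsilon)\subset\Omega$ and $D\ge\max\{1,|y-z|\}$, then $|v(y)-v(z)|\le CD\sqrt\varepsilon$.*

*(ii) If $\Omega$ is star-shaped with respect to a ball of radius $1-\varepsilon$, then*
$$\|u-v\|_\infty\le C\operatorname{diam}(\Omega)\sqrt\varepsilon .$$

**Proof.** In (ii), set $D=\operatorname{diam}\Omega$. Since $0\le u,v\le1$, we may assume in both parts that $D\sqrt\varepsilon\le1/400$. Put $\lambda=1-\sqrt\varepsilon$.

(i) Place the origin at $y$. Apply Proposition 2.2 with $Q=\{z\}$, the constant function $1$ on $Q$, and $T\equiv1$. Condition (2.3) follows from (P1). Using (P4), we obtain
$$v(y)\le e^{CD\sqrt\varepsilon}v(\lambda z)\le e^{CD\sqrt\varepsilon}\big(v(z)+D\sqrt\varepsilon\big).$$
Exchanging $y$ and $z$ and enlarging $C$ proves (i).

(ii) Place the origin at the center of the ball. Lemma 2.1 gives (2.3) with $Q=\overline\Omega$ and $T_\lambda=1-\lambda$. Proposition 2.2 and (P4) then yield
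$$v(0)\,u(\xi)\le e^{CD\sqrt\varepsilon}\big(v(\xi)+D\sqrt\varepsilon\big)\qquad(\xi\in\Omega).$$
Let $z$ be a maximum point of $v$. By (P4), $B(z,1)\subset\Omega$, so star-shapedness gives $[0,z]+B(0,1-\varepsilon)\subset\Omega$. By (i), $v(0)\ge1-CD\sqrt\varepsilon$. Hence $u\le v+C'D\sqrt\varepsilon$ with $C'$ absolute. The roles of $u$ and $v$ are symmetric. $\square$

We can now answer the question raised in the introduction.

**Theorem 3.2 (Non-convergence).** *Let $n\ge2$, let $\varepsilon>0$ be sufficiently small, and let $p_j\to\infty$ be any sequence. There is a $C^\infty$ domain $\Omega\subset\mathbb R^n$ of inradius $1$ and diameter at most $9$, star-shaped with respect to $B(0,1-\varepsilon)$, such that $(u_{p_j})$ has two uniform cluster points $u,\tilde u$ with*
$$\|u-\tilde u\|_\infty\ge\sqrt\varepsilon/30 .$$

**Proof.** Write $\varepsilon=50\eta^2$, $\alpha=\eta^5$, $x=(x_1,x')$ and $z_\pm=\pm3e_1$. Throughout, $\eta$ is smaller than an absolute constant.

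*Step 1: a family of domains.* Let $c(s)=\sqrt{1-(s-3)^2}$. Choose a profile $\rho\in C[0,4]\cap C^\infty[0,4)$ such that

- $\rho=1-6\eta^2$ on $[0,1]$ and $\rho=c$ on $[3-\alpha,4]$;
- $0\le\rho'\le12\eta^2$ on $[0,3]$ and $\rho>c$ on $[2,3-\alpha)$.

For instance, take $\rho'$ to be a bump supported in $(1,2)$ plus $\chi c'$. Here $\chi$ is a cutoff that vanishes to the left of $3-2\alpha$ and equals $1$ exactly to the right of $3-\alpha$.

The domain $\Omega_0=\{|x_1|<4,\ |x'|<\rho(|x_1|)\}$ is smooth and contains $B(z_\pm,1)$. Its outer normal satisfies $\langle y,\mathbf n(y)\rangle\ge1-43\eta^2$. Indeed, this quantity equals $(\rho-|y_1|\rho')/\sqrt{1+\rho'^2}$ for $|y_1|\le3$, and it is at least $1$ elsewhere.

Put $\Gamma=\{\nu\in\mathbb S^{n-1}:\nu_1>-\alpha\}$ and
$$Z=\{e_1\}\cup\Big\{-\tfrac\alpha2e_1\pm\sqrt{1-\tfrac{\alpha^2}4}\,e_i:\ 2\le i\le n\Big\}\subset\Gamma .$$
Then $0\in\operatorname{int}\operatorname{conv}Z$. For a small $\delta>0$, let $X$ consist of the functions $\varphi\in C^\infty(\mathbb S^{n-1})$ such that $\varphi\ge0$, $\|\varphi\|_{C^1}\le\delta$, $\varphi=0$ outside $\Gamma$, and $\varphi$ vanishes to infinite order on $Z$. This is a closed convex subset of $C^\infty(\mathbb S^{n-1})$, hence a complete metric space. The two subsets
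$$X^+=\{\varphi\in X:\varphi>0\text{ on }\Gamma\setminus Z\},\qquad X^0=\{\varphi\in X:\varphi=0\text{ near }Z\}$$
are dense. For $X^+$, take convex combinations with a fixed element of $X^+$. For $X^0$, multiply by a constant slightly less than $1$ and cut off in small neighborhoods of $Z$; the cutoffs converge in $C^\infty$ because $\varphi$ is flat on $Z$.

Let $P(\varphi)=\{z_++s\nu:0\le s<1+\varphi(\nu)\}$, and let $J$ be the reflection in $\{x_1=0\}$. For $(\varphi_-,\varphi_+)\in X\times X$ define
$$\Omega=\Omega_0\cup JP(\varphi_-)\cup P(\varphi_+),\qquad G=P(\varphi_+)\cup\big\{-2<x_1<3-\alpha,\ |x'|<\sqrt{1-\alpha^2}\big\}.$$
The boundary of $\Omega$ is a smooth, $C^1$-small normal graph over $\partial\Omega_0$. For small $\delta$ we thus have $\operatorname{diam}\Omega\le9$ and $\langle y,\mathbf n(y)\rangle>1-\varepsilon$ on $\partial\Omega$. Rays issued from $B(0,1-\varepsilon)$ can then cross $\partial\Omega$ only outwards, so $\Omega$ is star-shaped with respect to that ball.

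The auxiliary domain $G$ contains $\Omega\cap\{x_1>0\}$, the disc $\Sigma=\{x_1=0,\ |x'|\le1-6\eta^2\}$, and the set $[0,z_+]+B(0,1-\alpha^2)$.

We check that $d_G<1$ away from $z_+$. The points of $z_++Z$ lie outside $G$, which proves this in a punctured neighborhood of $z_+$ independent of $\delta$. When $\varphi_+=0$, the domain is a solid of revolution $G_0$ whose radius is less than $1$ except at $x_1=3$. So $d_{G_0}$ stays below a constant less than $1$ outside that neighborhood. Since $d_G\le d_{G_0}+\delta$, the assertion follows for small $\delta$.

A unit ball in $\Omega$ cannot be centered in $\{|x_1|\le1\}$, so it lies on one side of $\{x_1=0\}$. Consequently $\Omega$ has inradius $1$, and $d_\Omega=1$ only at $z_\pm$. By (P4), every ground state of $\Omega$ satisfies
$$\max\{u(z_-),u(z_+)\}=1. \tag{3.1}$$

*Step 2: ground states dip at the waist.* Let $u$ be a ground state of $\Omega$. On the cylinder $W=\{|x_1|\le1,\ |x'|\le1-6\eta^2\}$ consider the positive function
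$$\Phi(x)=f(x_1)\,k(1-3\eta^2-|x'|),\qquad f(x_1)=1+\frac{\eta x_1^2}{2},\qquad k(s)=\frac{\sin2\eta s}{2\eta}.$$
Suppose that $u/\Phi$ attains its maximum over $W$ at an interior point $x$. Choose a unit vector $e$ with $\langle x',e\rangle=|x'|$, and let $\Phi_e$ be obtained from $\Phi$ by replacing $|x'|$ with $\langle x',e\rangle$. A positive multiple of the smooth function $\Phi_e$ touches $u$ from above at $x$.

For $0<s\le1-3\eta^2$ we have $k'/k\ge(1-2\eta^2)/s>1$, so $|\nabla\Phi_e|>\Phi_e$ at $x$. Moreover $|f'|\le\eta$, $f''=\eta$, $f\ge1$ and $k''=-4\eta^2k$. Hence
$$\Delta_\infty\Phi_e=f'^2f''k^3+2ff'^2kk'^2+f^3k'^2k''\le\eta^2k\,(\eta-2k'^2)<0 .$$
This contradicts the subsolution property, so the maximum is attained on $\partial W$.

On the lateral boundary $u=0$. On the two ends $u\le d_\Omega\le1-6\eta^2-|x'|$. Since $(1-\eta^2)s\le k(s)\le s$ for $s\in[0,1]$, we conclude that
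$$u(x)\le\frac{1-|x|}{(1-\eta^2)(1+\eta/2)}\qquad(x\in\Sigma). \tag{3.2}$$

*Step 3: one chamber prevails.* Suppose that $\varphi_-\in X^+$ and $\varphi_+\in X^0$. The sphere $\partial B(z_-,1)$ meets $\partial\Omega$ only in $J(z_++(Z\cup\partial\Gamma))$, which has zero surface measure. In contrast, $G$ satisfies the hypotheses of Lemma 2.3(ii) with center $z_+$. The two parts of that lemma give $\mu_p(\Omega)<\mu_p(G)$ for large $p$. Let $g_p$ be the first eigenfunction of $G$. By Lemma 2.4,
$$u_p(z_+)\le\max_\Sigma u_p/g_p .$$

Let $u$ be any cluster point of $u_p$. Along a further subsequence, $g_p$ converges to a ground state $g$ of $G$, and necessarily $g(z_+)=1$. Theorem 3.1(i), applied in $G$ with $\alpha^2$ in place of $\varepsilon$, gives $g(0)\ge1-3C\alpha\ge1-6\eta^4$. On $\Sigma$ we have $1-|x|\ge6\eta^2$, so (P4) yields
$$g(x)\ge1-|x|-6\eta^4\ge(1-\eta^2)(1-|x|)\qquad(x\in\Sigma).$$
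Combining this with (3.2), we obtain
$$u(z_+)\le(1-\eta^2)^{-2}(1+\eta/2)^{-1}\le1-\eta/3 .$$
Thus $u_p(z_+)<1-\eta/4$ for all large $p$. By reflection, the same holds at $z_-$ when $(\varphi_-,\varphi_+)\in X^0\times X^+$.

*Step 4: both chambers prevail infinitely often.* For fixed $p>n$, the function $u_p$ depends continuously on $(\varphi_-,\varphi_+)$ in the uniform norm. To see this, let the parameters converge. By star-shapedness, the corresponding domains satisfy $(1+\delta_i)^{-1}\Omega\subset\Omega_i\subset(1+\delta_i)\Omega$ with $\delta_i\to0$. Hence $\mu_p(\Omega_i)\to\mu_p(\Omega)$. The normalized eigenfunctions are bounded in $W^{1,p}(\mathbb R^n)$. Each of their uniform cluster points belongs to $W_0^{1,p}(\Omega)$, has maximum $1$ and minimizes the Rayleigh quotient. By simplicity it equals $u_p$.

We may assume that all $p_j>n$. The sets
$$O_i^\pm=\big\{(\varphi_-,\varphi_+)\in X\times X:\ u_{p_j}(z_\pm)<1-\eta/4\ \text{ for some }j\ge i\big\}$$
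are therefore open, and they are dense by Step 3. By Baire's theorem, some pair belongs to all of them. For the corresponding domain, $(u_{p_j})$ has cluster points $u,\tilde u$ with $u(z_+)\le1-\eta/4$ and $\tilde u(z_-)\le1-\eta/4$. By (3.1), $\tilde u(z_+)=1$. Hence $\|u-\tilde u\|_\infty\ge\eta/4\ge\sqrt\varepsilon/30$. $\square$

The two cluster points are not proportional, so no other normalization of $u_p$ produces a nonzero limit. Together, the theorems locate the threshold for convergence and give the order of the oscillation beyond it.

**Corollary 3.3 (Sharp oscillation law).** *For $n\ge2$, let $\omega(\varepsilon)$ be the supremum of $\limsup_{p,q\to\infty}\|u_p-u_q\|_\infty$ over all domains in $\mathbb R^n$ of inradius $1$ and diameter at most $9$ that are star-shaped with respect to a ball of radius $1-\varepsilon$. Then, for all small $\varepsilon>0$,*
$$\sqrt\varepsilon/30\le\omega(\varepsilon)\le9C\sqrt\varepsilon .$$
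*At the endpoint $\varepsilon=0$, which includes convex domains, the ground state is unique and $u_p$ converges, whatever the diameter.*

**Proof.** The lower bound is Theorem 3.2. Since cluster points of $u_p$ are ground states, the upper bound is Theorem 3.1(ii). For the last assertion, let $\varepsilon\downarrow0$ in that theorem. $\square$

**Remark 3.4 (open question).** Our domains touch their inscribed balls to infinite order, and Step 4 depends on this flexibility. We do not know whether $u_p$ must converge when the boundary is real-analytic.

## References

[AH] W. Allegretto, Y. X. Huang, A Picone's identity for the $p$-Laplacian and applications, *Nonlinear Anal.* 32 (1998).

[AS] S. N. Armstrong, C. K. Smart, An easy proof of Jensen's theorem on the uniqueness of infinity harmonic functions, *Calc. Var. Partial Differential Equations* 37 (2010).

[BBT] F. Bozorgnia, L. Bungert, D. Tenbrinck, The infinity Laplacian eigenvalue problem: reformulation and a numerical scheme, arXiv:2004.08127.

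[CEG] M. G. Crandall, L. C. Evans, R. F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, *Calc. Var. Partial Differential Equations* 13 (2001).

[CF] G. Crasta, I. Fragalà, Rigidity results for variational infinity ground states, arXiv:1702.01043.

[CH] J.-R. Chazottes, M. Hochman, On the zero-temperature limit of Gibbs states, *Comm. Math. Phys.* 297 (2010).

[CR] D. Coronel, J. Rivera-Letelier, Sensitive dependence of Gibbs measures at low temperatures, *J. Stat. Phys.* 160 (2015).

[DD] A. Daniilidis, D. Drusvyatskiy, The slope robustly determines convex functions, arXiv:2303.16277.

[HSY] R. Hynd, C. K. Smart, Y. Yu, Nonuniqueness of infinity ground states, *Calc. Var. Partial Differential Equations* 48 (2013).

[JLM] P. Juutinen, P. Lindqvist, J. J. Manfredi, The $\infty$-eigenvalue problem, *Arch. Ration. Mech. Anal.* 148 (1999).

[L] P. Lindqvist, On the equation $\operatorname{div}(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$, *Proc. Amer. Math. Soc.* 109 (1990).

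[LL] E. Lindgren, P. Lindqvist, On $\infty$-ground states in the plane, arXiv:2102.08869.

[S] B. Simon, Semiclassical analysis of low lying eigenvalues IV. The flea on the elephant, *J. Funct. Anal.* 63 (1985).

[Y] Y. Yu, Some properties of the ground states of the infinity Laplacian, *Indiana Univ. Math. J.* 56 (2007).
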